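# Discrete wave turbulence for the two-dimensional cubic Schrödinger equation: a derivation of Kraichnan's equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cubic NLS on a square torus of size $L$ with Gaussian random data, in the regime where exact resonances dominate and the wave kinetic equation does not apply. We prove that on the nonlinear time scale the Fourier modes converge, as $L\to\infty$, to independent Gaussian processes. Their covariance solves a closed equation with memory: Kraichnan's direct interaction approximation on the resonant manifold. The result holds for every scaling law $\gamma>1$ and on the entire lifespan of the limit equation.

## 1. Introduction

### 1.1 The result

Let $\mathbb Z_L^2=L^{-1}\mathbb Z^2$, let $n_0\ge0$ be continuous and compactly supported on $\mathbb R^2$, and let $(g_k)$ be independent standard complex Gaussians. On $(\mathbb R/2\pi L\mathbb Z)^2$ consider the global smooth solution of
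$$i\partial_tu=-\Delta u+|u|^2u,\qquad u(0,x)=\varepsilon\sum_{k\in\mathbb Z_L^2}\sqrt{n_0(k)}\,g_ke^{ik\cdot x}.\tag{1}$$
Put
$$\lambda=\Big(\frac{\zeta(2)}{2L^2\log L}\Big)^{1/2},\qquad T=\frac{\lambda}{\varepsilon^2},\qquad \mathfrak m=\sum_kn_0(k)|g_k|^2,$$
and define $a_k(t)$ by
$$u(Tt,x)=\varepsilon e^{-2i\lambda\mathfrak mt}\sum_ka_k(t)e^{ik\cdot x-iT|k|^2t}.$$

Let $\mu_k$ be the resonant measure $\delta(k-k_1+k_2-k_3)\,\delta(|k|^2-|k_1|^2+|k_2|^2-|k_3|^2)$. Explicitly, with $e_\phi=(\cos\phi,\sin\phi)$,
$$\int F\,d\mu_k=\frac12\int_0^\pi\!\!\int_{\mathbb R^2}F(k+\xi e_\phi,\;k+\xi e_\phi+\eta e_\phi^\perp,\;k+\eta e_\phi^\perp)\,d\xi\, d\eta\, d\phi .$$
The limit equation has two real unknowns, a response $R_k(t,s)$, defined for $s\le t$, and a covariance $G_k(t,s)$:
$$\partial_tR_k(t,s)=-\int_s^t\Sigma_k(t,r)R_k(r,s)\,dr,\qquad R_k(s,s)=1,\tag{2}$$
$$G_k(t,s)=n_0(k)R_k(t,0)R_k(s,0)+\int_0^t\!\!\int_0^sR_k(t,r)\Pi_k(r,r')R_k(s,r')\,dr'dr.\tag{3}$$
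Here, with all factors evaluated at the same pair of times,
$$\Pi_k=2\int G_{k_1}G_{k_2}G_{k_3}\,d\mu_k,\qquad \Sigma_k=2\int\big(R_{k_1}G_{k_2}G_{k_3}-G_{k_1}R_{k_2}G_{k_3}+G_{k_1}G_{k_2}R_{k_3}\big)\,d\mu_k.\tag{4}$$
A *solution* on $[0,\tau]$ is a continuous pair such that $R$ and $\langle k\rangle^5G$ are bounded and each $G_k$ is a positive semidefinite kernel. By Lemma 3 there is a unique maximal solution, on an interval $[0,\tau_*)$. It continues as long as $\sup_k\langle k\rangle^5G_k(t,t)$ stays bounded.

**Theorem 1.** *Fix $\delta>0$ and any $\tau<\tau_*$. Let $\varepsilon=\varepsilon(L)$ be such that $T\ge L^{2+\delta}$. Then for every $r\ge1$, as $L\to\infty$,*
$$\mathbb E\prod_{i=1}^ra_{k_i}(t_i)\overline{a_{l_i}(s_i)}-\sum_{\pi\in S_r}\prod_{i=1}^r\mathbf 1_{k_i=l_{\pi(i)}}G_{k_i}(t_i,s_{\pi(i)})\longrightarrow0,\tag{5}$$
*uniformly in $k_i,l_i\in\mathbb Z_L^2$ and $t_i,s_i\in[0,\tau]$. In particular $\sup_{k,\,t\le\tau}\big|\mathbb E|a_k(t)|^2-G_k(t,t)\big|\to0$.*

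Moments with unequal numbers of $a$ and $\bar a$ vanish by phase invariance. So the modes become independent Gaussian processes.

In the usual notation the strength of the nonlinearity is $\varepsilon^2L^2=L^{-\gamma}$, so that $T\asymp L^{1+\gamma}/\sqrt{\log L}$. The theorem covers all $\gamma>1$, with no lower bound on $\varepsilon$.

The theorem also gives the nonlinear dynamics in the setting of Faou and Mouzard [FM].

**Corollary 2.** *Let $u^h$ solve the cubic NLS on $\mathbb R^2$ with datum $e^{-h^2|x|^2/2}u(0,x)$. Put $v(t)=e^{-it\Delta}u^h(t)$ and $\langle v\rangle_{k,\sigma}=\int e^{-|\xi-k|^2/2\sigma^2}\hat v(\xi)\,d\xi$. Under the assumptions of Theorem 1, let $h\to0$, then $\sigma\to0$, then $L\to\infty$. For finitely many distinct lattice points $k$, each converging in $\mathbb R^2$, the processes*
$$(2\pi)^{-2}\varepsilon^{-1}e^{2i\lambda\mathfrak mt}\langle v(Tt)\rangle_{k,\sigma},\qquad 0\le t\le\tau,$$
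*converge in finite-dimensional distributions to independent circular Gaussian processes with covariances $G_k$.*

### 1.2 Previous results

In dimension $d\ge3$, Deng and Hani derived the wave kinetic equation for $0<\gamma<1$, and for $\gamma=1$ on generic tori [DH1, DH2]. They later reached the full lifespan of the kinetic solution [DH3]. On the square torus with $\gamma>1$, exact resonances dominate and that description is unavailable [DH2, §1.3]. This is the regime of *discrete wave turbulence*, where the following was known.

* For deterministic data with coherent phases, Faou, Germain and Hani derived the continuous resonant equation [FGH]; see also [BGHS].
* For random data, Faou and Mouzard [FM] computed the first terms of the expansion of the variance. For times beyond $L^{2+\delta}$ they found a term proportional to $t^2L^2\log L\,\mathcal K(n_0)$, where $\mathcal K$ is the kinetic collision operator. Their smallness assumption restricts time to a vanishing fraction of $T$.
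* Dymov, Kuksin, Maiocchi and Vlăduţ [DKMV] treated the damped and driven resonant system at the present scaling. Their result concerns the second-order truncation of the formal series, not the solution.
* For resonant systems with random couplings, Dartois et al. [DELRV] proved order by order that "melonic" diagrams dominate.
* Limit theorems exist for systems driven by trivial resonances; see [Z] and the references there. For NLS those resonances only produce the phase $e^{-2i\lambda\mathfrak mt}$.

Equations of the type (2)–(4) were introduced by Kraichnan [K] as a closure approximation. They are known to be exact for certain models with random couplings; see [HR], and [BDG] for a rigorous instance.

To my knowledge, Theorem 1 is the first limit theorem for NLS with random data in the discrete regime, in any dimension, that reaches times on which the spectrum changes by order one. It also appears to be the first derivation of Kraichnan's equations from a PDE with neither random couplings nor noise.

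From (2)–(4),
$$G_k(t,t)=n_0(k)+2t^2\mathcal K(n_0)(k)+o(t^2),$$
where
$$\mathcal K(n)(k)=\int\big(n_{k_1}n_{k_2}n_{k_3}-n_kn_{k_2}n_{k_3}+n_kn_{k_1}n_{k_3}-n_kn_{k_1}n_{k_2}\big)\,d\mu_k .$$
So the term found in [FM] is, up to normalization, the first Taylor coefficient of an evolution with memory. We do not treat $\gamma\le1$ or non-Gaussian data, and we give no rate of convergence.

### 1.3 Method

We regard the solution as a function of $g$ and measure the operator norm of its derivative in $g$. The proof has three parts.

1. The resonant nonlinearity is a bounded trilinear map in this norm, with no logarithmic loss (Section 3). This replaces the analysis of Feynman diagrams of growing order.
2. A classification of diagrams of fixed order (Section 4) gives approximate solutions whose norms are controlled by $R$ and $G$ alone (Section 5). This is why the whole lifespan is reached.
3. A perturbation argument removes the residual and the nonresonant terms (Section 6).

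Several tools come from elsewhere. Flattening norms of tensors are used as in [DNY], and bounds by acyclic orientations as in [MS]. For Fock space bounds on random matrices see [BKNPW]. The corrected iteration (15) is modelled on Bolthausen's iteration [B] and on approximate message passing.

## 2. Preliminaries

Throughout, $L$ is large, $\Lambda=\log L$, and $\omega=2T/L^2\ge L^\delta$. A quantity is *negligible* if it is $O(\Lambda^{-A})$ for every $A$. A *box* is a set $B=q_B+[0,1)^2$ with $q_B\in\mathbb Z^2$.

For $j\in\mathbb Z$, let $\mathcal Q_j$ be the set of lattice quadruples with
$$k=k_1-k_2+k_3,\qquad k_1,k_3\ne k,\qquad L^2(k_1-k)\cdot(k_3-k)=j.$$
By conservation of mass, (1) becomes
$$\partial_ta=\mathcal N_t(a,a,a),\qquad \mathcal N_t=\sum_je^{ij\omega t}N_j,\qquad N_j(a,b,c)_k=-i\lambda\sum_{\mathcal Q_j}a_{k_1}\bar b_{k_2}c_{k_3}+\mathbf 1_{j=0}\,i\lambda a_k\bar b_kc_k.\tag{6}$$
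For a trilinear map $N$ we abbreviate $N(a)=N(a,a,a)$. We write $N[y,y']$ for any of the real-linear maps obtained by inserting $y,y'$ in two of the three slots. Each is a matrix, possibly composed with complex conjugation.

### 2.1 The limit equation

Write $\|G\|=\sup\langle k\rangle^5|G|$.

**Lemma 3.** *The system (2)–(4) has a unique maximal solution. If $\tau_*<\infty$, then $\langle k\rangle^5G_k(t,t)$ is unbounded on $[0,\tau_*)\times\mathbb R^2$.*

*Fix $\tau<\tau_*$. Set $G^0=0$, and let $G^{m+1}$ be the right side of (3) with the true $R$ and with $\Pi$ computed from $G^m$. Then $\|G^m-G\|\to0$ on $[0,\tau]$.*

*Proof.* For fixed $\phi$, confining two of $k_1,k_2,k_3$ to boxes confines $(\xi,\eta)$ to a set of bounded area. Also $\max|k_i|\ge|k|/3$. So at each pair of times
$$\|\Pi\|\le C\|G\|^3,\qquad \|\Sigma\|_\infty\le C\|R\|_\infty\|G\|^2,$$
with the corresponding multilinear bounds. By the Schur product theorem, $G\mapsto\Pi$ preserves positive semidefinite kernels and is monotone on them.

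Suppose a solution is given on $[0,t_1]$, where $t_1=0$ is allowed. Consider its continuous extensions to $[0,t_1+\eta]$ that have $G$ positive semidefinite and lie within distance 1 of $(R,G)(t\wedge t_1,s\wedge t_1)$. Update $R$ by the integrated form of (2), and then $G$ by (3) using the new $R$. All changes come from integrals over sets of measure $O(\eta)$. So this map is a contraction when $\eta$ is small in terms of upper bounds for $t_1$ and the norms. This gives existence, uniqueness, and continuation while $R$ and $G$ stay bounded.

The diagonal of $G$ controls $G$, by positivity. If $\|G\|$ is bounded on a bounded interval, then $A(t_1)=\sup_{s\le t\le t_1}e^{-K(t-s)}\|R(t,s)\|_\infty$ satisfies $A\le1+CA^2/K$. For large $K$, continuity gives $A\le2$. This proves the continuation criterion.

By monotonicity, $0\le G^m\le G$ as kernels, so $\|G^m\|\le\|G\|$. Hence the norm $d_m(t)$ of $G-G^m$ on $[0,t]^2$ satisfies $d_{m+1}(t)\le C\int_0^td_m$, and tends to zero. ∎

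From now on $\tau<\tau_*$ is fixed and all times lie in $[0,\tau]$.

### 2.2 Lattice rectangles

For $0\ne v\in\mathbb Z_L^2$, let $\nu(v)\in\mathbb Z^2$ be the primitive vector parallel to $v$, up to sign. The elements of $\mathcal Q_0$ are nondegenerate rectangles. The *height* of a rectangle is $|\nu(v)|$, where $v$ is any side. A rectangle is *generic* if its height exceeds $H=e^{\sqrt\Lambda}$. Note that $1/H$ is negligible. Let $N^\sharp$ be the part of $N_0$ given by generic rectangles.

**Lemma 4.** *In (a)–(c), all points are confined to prescribed boxes, and the constants are absolute.*

*(a) At most $CL$ elements of $\mathcal Q_j$ have two given entries. For rectangles the bound is $CL^{2/3}$ if the given corners are opposite, and $1+CL/|\nu(v)|$ if they span a side $v$.*

*(b) At most $CL^2\Lambda$ elements of $\mathcal Q_j$ have one given entry. At most $CL^2\sqrt\Lambda$ nongeneric rectangles do.*

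*(c) Fix $x\ne x'$. Consider pairs of rectangles with a common side or a common diagonal $bc$, having $x$ and $x'$ respectively as a third corner. The pairs in which $bc$ is a side and $x,x'$ are adjacent to the same endpoint number at most $C(1+L/|\nu(x-x')|)^2$, and have height $|\nu(x-x')|$. The other pairs number at most $CL^{5/3}$.*

*(d) We have $\lambda^2\sum_{\rm generic}F(k_1,k_2,k_3)-\int F\,d\mu_k\to0$. This holds uniformly for bounded $k$ and for $F$ in a bounded equicontinuous family with common compact support.*

*Proof.* In a square of bounded size, a line of direction $\nu$ contains at most $1+CL/|\nu|$ lattice points. A circle contains at most $CL^{2/3}$, by Jarník's bound for points in convex position [J]. Put $v=k_1-k$ and $w=k_3-k$.

(a) Given $v$, the point $w$ lies on a line, and vice versa. Given $v+w$ or $v-w$, the point $v$ lies on a circle.

(b) The $v$ with $|\nu(v)|>L$ contribute $O(L^2)$. Each $\nu$ with $|\nu|\le L$ contributes $O(L^2/|\nu|^2)$. Sum over $\nu$.

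(c) In the first case, $b$ lies on the line $xx'$ and $c-b$ is perpendicular to it. If $bc$ is a diagonal, its midpoint lies on the bisector of $xx'$, which gives $CL$ choices. Then $b$ lies on a known circle. In the remaining case, say $x$ is adjacent to $b$ and $x'$ to $c$. Then $d=c-b$ lies on the circle $(x'-x-d)\cdot d=0$, and $b$ lies on the line through $x$ perpendicular to $d$.

(d) Write $v=m\nu/L$ and $w=m'\nu^\perp/L$. As in (b), heights above $L/\Lambda$ contribute $O(\log\Lambda/\Lambda)$. For the other $\nu$, the sum over $m,m'$ is a Riemann sum of mesh $|\nu|/L\le1/\Lambda$. It equals $L^2|\nu|^{-2}$ times $\iint F\,d\xi\, d\eta+o(1)$, evaluated at the angle $\phi_\nu$ of $\nu$. Primitive vectors have density $1/\zeta(2)$ in every sector. Partial summation therefore gives
$$\sum_{H<|\nu|\le L/\Lambda}|\nu|^{-2}f(\phi_\nu)=\frac{\Lambda}{\zeta(2)}\Big(\int_0^\pi f+o(1)\Big).$$
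Finally, $\lambda^2L^2\Lambda/\zeta(2)=1/2$. ∎

We divide $\mathcal Q_0$ into two *sectors*, according to whether the direction of $k_1-k$ modulo $\pi$ lies in $[0,\pi/2)$ or in $[\pi/2,\pi)$. Thus:

$$\text{Corresponding sides of two rectangles in one sector are never perpendicular.}\tag{7}$$

## 3. A trilinear estimate without logarithmic loss

### 3.1 Gaussian matrices

A *flattening* of a tensor is the matrix obtained by dividing its indices into inputs and outputs. We often use Schur's test: the squared norm of a matrix is at most the product of its largest absolute row sum and its largest absolute column sum.

On Gaussian $L^2$, multiplication by $g_k$ is $\alpha_k^*+\beta_k$, and multiplication by $\bar g_k$ is $\beta_k^*+\alpha_k$. Here $\alpha,\beta$ are independent families of bosonic annihilation operators. Wick monomials correspond to normally ordered products.

For a matrix $Y$ of operators, let $\|Y\|_F$ be the norm of its compression to polynomials of degree at most $\Lambda^5$. Then $\|Y\|_F^2\le\|Y^*Y\|_F$. For a random matrix $X$, let $\|X\|_{L^p}$ be the $L^p$ norm of its operator norm. We use two facts.

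**(F1)** If $X$ has size $L^{O(1)}$ and polynomial entries of bounded degree, then $\|X\|_{L^p}\le2\|X\|_F$ for $p\le\Lambda^{9/2}$.

Indeed, take $n=\lceil\Lambda^{9/2}\rceil$ and compute in the vacuum. This gives $\mathbb E\operatorname{tr}(X^*X)^n\le L^{O(1)}\|X\|_F^{2n}$.

**(F2)** A normally ordered expression of degree $q$ has $\|\cdot\|_F$ at most $\Lambda^{5q/2}$ times the norm of a flattening of its kernel. The inputs are the column index and the annihilation indices.

This follows from $\sum\|\alpha_{i_1}\cdots\alpha_{i_s}f\|^2\le\Lambda^{5s}\|f\|^2$ for $f$ of degree at most $\Lambda^5$, which also holds for mixed families.

**Lemma 5.** *Let $\mathcal S\subset\mathcal Q_j$ have its four entries in prescribed boxes. Name these entries $k,l,b,c$, in any fixed order. Let $g,g'$ be independent, let $E_{kl}$ be the matrix units, and put*
$$X=\lambda\sum_{\mathcal S}g_bg'_cE_{kl}.$$
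*Then $\|X\|_F\le C\Lambda^5$. If $j=0$, then $\|X\|_F\le C(\rho+\Lambda^{-1/2})$, where $\rho^2/\lambda^2$ is the largest number of elements of $\mathcal S$ with one given entry.*

*Proof.* By Lemma 4(a,b) and Schur's test, all nontrivial flattenings of $\lambda\mathbf 1_{\mathcal S}$ have bounded norm. So (F2) gives the first claim.

Let $j=0$. We may assume that $\mathcal S$ lies in one sector. Up to adjoints and renaming, $X$ is a sum of four operators of the forms
$$Y_1=\lambda\sum E_{kl}\alpha_b^*\gamma_c^*,\qquad Y_2=\lambda\sum E_{kl}\alpha_b^*\gamma_c,$$
where $\alpha,\gamma$ are independent families. Put $Z=\lambda\sum E_{(k,b),l}\gamma_c$, and mark a second element of $\mathcal S$ by tildes. Then
$$Y_1^*Y_1=\lambda^2\sum_{k=\tilde k}E_{\tilde ll}(\delta_{b\tilde b}+\alpha_b^*\alpha_{\tilde b})(\delta_{c\tilde c}+\gamma_c^*\gamma_{\tilde c}),$$
$$Y_2^*Y_2=Z^*Z+\lambda^2\sum_{k=\tilde k}E_{\tilde ll}\,\alpha_b^*\gamma_{\tilde c}^*\alpha_{\tilde b}\gamma_c,$$
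$$ZZ^*=\lambda^2\sum_{l=\tilde l}E_{(k,b),(\tilde k,\tilde b)}(\delta_{c\tilde c}+\gamma_{\tilde c}^*\gamma_c).$$
Since $Z$ lowers the degree, $\|Z^*Z\|_F\le\|ZZ^*\|_F$. The two terms without operators have norms at most $\rho^2$ and $C\lambda^2L^2\le C/\Lambda$. In every other term, each row or column sum of the flattening in (F2) is $\lambda^2$ times a count of one of two types.

*Type 1. The rectangles share two named corners, say $k,b$, and $l,\tilde c$ are given.* If $l=\tilde c$, they are the same rectangle with the names $l,c$ exchanged. Then $l$ and $\tilde l$ are the two neighbours of $k$, which contradicts (7). If $l\ne\tilde c$, Lemma 4(c) gives $CL^{5/3}$. Its first case does not occur, because the given corners have different names.

*Type 2. The rectangles share one named corner $s$. Two further corners of the first are given, and the corner $z$ of the second with the remaining name is given.* If the two given corners of the first rectangle are opposite, the count is at most $CL^{2/3}\cdot L$.

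Otherwise they span a side $v$, and $s$ runs over a fixed line perpendicular to $v$. The side $sz$ of the second rectangle corresponds to a side of the first that is parallel to $v$. By (7), $z$ is not on that line. So the at most $CL$ choices of $s$ give distinct vectors $\nu(z-s)$. The count is therefore at most
$$\sum_s\Big(1+\frac{CL}{|\nu(z-s)|}\Big)\le CL\sum_{i\le CL}i^{-1/2}\le CL^{3/2}.$$

By (F2), all these terms are $O(\Lambda^{10}L^{-1/3})$. ∎

### 3.2 Fields

A *field* is a finitely supported family $y=(y_k)_{k\in\mathbb Z^2_L}$ of polynomials in $g,\bar g$ with the following symmetry. For all $\theta\in\mathbb R$ and $x\in\mathbb R^2$, replacing every $g_l$ by $e^{i(\theta+x\cdot l)}g_l$ multiplies $y_k$ by $e^{i(\theta+x\cdot k)}$. Consequently
$$\mathbb Ey_k=0,\qquad\mathbb Ey_ky'_l=0,\qquad\mathbb Ey_k\overline{y'_l}=0\quad(k\ne l).\tag{8}$$
The maps $N_j$ send fields to fields. Let $Dy$ be the derivative in $g$, a real-linear operator on $\ell^2$. Define
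$$\|y\|_p=\sum_B\|\mathbf 1_BDy\|_{L^p}.$$

We use the Maurey–Pisier inequality [P, Theorem 2.2]. If $F$ is locally Lipschitz with values in a finite-dimensional normed space, and $g'$ is an independent copy of $g$, then
$$\|F-\mathbb EF\|_{L^p}\le\tfrac\pi2\|DF(g)g'\|_{L^p}.\tag{9}$$
In particular,
$$\|y_k\|_{L^p}\le C\sqrt p\,\|y\|_p.\tag{10}$$

**Proposition 6.** *Let all exponents lie in $[2,\Lambda^{9/2}]$, with $1/p=\sum1/p_i$. For all fields and every box $B$,*
$$\sum_{B'}\|\mathbf 1_{B'}N[y_1,y_2]\mathbf 1_B\|_{L^p}\le c_N\|y_1\|_{p_1}\|y_2\|_{p_2},\qquad\|N(y_1,y_2,y_3)\|_p\le3c_N\prod_{i=1}^3\|y_i\|_{p_i}.$$
*One may take $c_N=C$ for $N_0$ and $N^\sharp$, $c_N=C\Lambda^{-1/4}$ for $N_0-N^\sharp$, and $c_N=C\Lambda^5$ for every $N_j$.*

*Proof.* The second bound follows from the first by the product rule and Hölder's inequality. For the first, we may assume that each $y_i$ is supported in one box. Only boundedly many $B'$ then occur.

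Write $X(y_1,y_2)=\mathbf 1_{B'}N[y_1,y_2]\mathbf 1_B$. By (8), only the last term of (6) contributes to $\mathbb EX$, and it contributes at most $C\lambda\|y_1\|_2\|y_2\|_2$. By (9), it remains to bound $X(Dy_1g',y_2)$ and the symmetric term.

If $A$ is a real-linear contraction, adding an independent centred Gaussian vector to $Ag'$ produces a standard one. So by Jensen's inequality, conditionally on $g$, we may replace $Dy_1g'$ by $\|Dy_1\|g'$, with $g'$ now indexed by the box of $y_1$. Hölder's inequality gives
$$\|X(Dy_1g',y_2)\|_{L^p}\le\|y_1\|_{p_1}\|X(g',y_2)\|_{L^{p_2}}.$$
Conditionally on $g'$, the matrix $X(g',y_2)$ is centred. Apply (9) and the same comparison once more. By independence,
$$\|X(g',y_2)\|_{L^{p_2}}\le\tfrac\pi2\|y_2\|_{p_2}\|X(g',g'')\|_{L^{p_2}}.$$
Now use (F1), Lemma 5 and Lemma 4(b). The last term of (6) contributes $O(\lambda\Lambda^5)$, by (F2). ∎

## 4. Diagrams of fixed order

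In Sections 4 and 5, graphs have fixed size and frequencies lie in fixed bounded sets. Constants in $O(\cdot)$ may depend on these bounds. Constants written $C$ do not. All estimates are uniform in the time variables.

### 4.1 Networks

A *network* is a connected graph, with loops and multiple edges allowed, in which every vertex has two positive and two negative half-edges. An edge joins half-edges of opposite signs. Unmatched half-edges are *legs*, and there is at least one. A bare edge, with two legs and no vertex, counts as a tree.

A *labelling* assigns a frequency to each edge and leg. At each vertex the four labels must form a generic rectangle, with equal signs at opposite corners. A network $\Gamma$ defines the nonnegative tensor
$$\Gamma(\text{labels of the legs})=\lambda^{\#\text{vertices}}\cdot\#\{\text{labellings extending them}\}.$$
Upper bounds for flattenings pass to any tensor dominated entrywise by $\Gamma$.

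Suppose two vertices are joined by three edges. Their two remaining labels are then equal. Delete both vertices and join the two loose ends. By Lemma 4(b), the old tensor is entrywise $O(1)$ times the new one. Repeating this until no triple edge remains gives a *reduction* of $\Gamma$. A cycle through a vertex that is not deleted remains a cycle, possibly a loop.

**Lemma 7.** *Let $\Gamma$ have no triple edge, and divide its legs into nonempty sets of inputs and outputs. The flattening has norm $O(1)$. The norm is negligible unless one of the following holds.*

*(I) $\Gamma$ is a tree, and cutting one edge or leg separates the inputs from the outputs.*

*(II) $\Gamma$ is a ladder. That is, it contains a sequence of one or more rungs, each a pair of vertices joined by a double edge. Consecutive rungs are joined by two disjoint edges. A tree carrying only inputs is attached to each vertex of the first rung, and a tree carrying only outputs to each vertex of the last. These trees may be bare legs, and there is nothing else.*

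*In case (II), up to a negligible error, we may keep only the labellings in which the two edges entering each rung have equal labels. The two vertices of each rung then carry the same rectangle, and the resulting tensor has entries $O(1/L)$.*

*Proof.* Suppose that removing a vertex leaves a component without legs. Sum the signs and the signed labels over that component. This shows that it is attached by two edges with equal labels. Rectangles are nondegenerate, so the tensor vanishes. The same holds if there is a loop.

Otherwise, join all inputs to a new source, join all outputs to a new sink, and join the source to the sink. The resulting graph is 2-connected. By the $st$-numbering theorem [LEC], its vertices can be ordered with the source first and the sink last, so that every other vertex has both an earlier and a later neighbour. Orient the edges by this order.

For any acyclic orientation in which each vertex has an incoming and an outgoing edge, the flattening of $\Gamma$ is a product of flattenings of single vertices, tensored with identities. Call a vertex a *split* if it has one incoming edge, and a *merge* if it has three. These have norm $O(1)$ by Lemma 4(b). A vertex with two incoming edges has norm $O(1/H)$ by Lemma 4(a). This proves the first claim, and we may assume that every vertex is a split or a merge.

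We also allow *blocks*. A block has inputs $x,x'$, outputs $y,y'$, and tensor $\delta_{xx'}\delta_{yy'}S(x,y)$, where $S\ge0$ has row and column sums $O(1)$ and entries $O(1/L)$. Its norm is $O(1)$. If one of its edges is reversed, its norm is $O(L^{-1/2})$.

Call an edge *bad* if it goes from a split or block to a merge or block. Any directed path from a split or block to a merge or block contains a bad edge. Choose a bad edge $\mathsf v\to\mathsf w$ whose endpoints are closest in a linear order compatible with the orientation. Then no directed path from $\mathsf v$ to $\mathsf w$ passes through a third vertex. There are four cases.

* *The edge is simple.* Reverse it. The orientation stays acyclic and both endpoints now have negligible norm. So $\Gamma$ is negligible.
* *It is a double edge between a block and an ordinary vertex.* Two corners of a rectangle coincide, so the tensor vanishes.
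* *It is a double edge between two blocks.* Their product is a block.
* *It is a double edge from a split to a merge.* Each of the two vertices has one further input and one further output. Call the inputs $x,x'$ and the outputs $y,y'$. Three corners determine a rectangle, so $x=x'$ if and only if $y=y'$. By Lemma 4(c) and Schur's test, the part with $x\ne x'$ has norm $O(H^{-2})$. By Lemma 4(a,b), the rest is a block.

In the last two cases contract the pair to a block, which preserves acyclicity, and repeat.

When no bad edge remains, all ancestors of a merge or block are merges, and all descendants of a split or block are splits. A merge has one outgoing edge and a split has one incoming edge. By connectedness, we obtain (I) if there is no block, and (II) if there is one. In case (II), the labels on the attached trees are determined by the legs, which gives the bound on the entries. ∎

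We record two consequences for an arbitrary network.

**(S1)** If there is a single output and a reduction has a cycle, the flattening is negligible.

**(S2)** Suppose a vertex $\mathsf v$ carries both an input leg and an output leg. It is never deleted. The flattening is negligible unless the reduction is a tree, or its only cycle is a double edge at $\mathsf v$. In the tree case it is negligible unless the other legs are all inputs or all outputs.

### 4.2 Wick polynomials

A random vector or matrix is *carried by* $\Gamma$ if it has the form
$$\sum A(\,\cdot\,,i_1,\dots,i_q)\,{:}g^\pm_{i_1}\cdots g^\pm_{i_q}{:}\,,\qquad |A|=O(\Gamma).$$
Here $g^+=g$, $g^-=\bar g$, and the colons denote Wick ordering. The indices $i_1,\dots,i_q$ label the legs other than the vector or matrix indices. We call these legs *leaves*; their signs determine the conjugations.

An object carried by $\Gamma$ is also carried by its reductions. By (F2), the norm $\|\cdot\|_F$ of such a matrix is bounded by $\Lambda^{O(1)}$ times the largest flattening of $\Gamma$ that has the row leg as an output and the column leg as an input.

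A *tree field* is a finite sum of fields carried by trees. In such a tree, the *top* is the vertex at the output leg, and its *branches* are the subtrees attached to it. A *null field* is a finite sum of fields carried by networks with a cycle and no triple edge. Both classes are stable under bounded deterministic Fourier multipliers and time integration.

By Wick's formula, $N^\sharp(y_1,y_2,y_3)$ is a sum over pairings of leaves that belong to different factors. Each term is carried by the network obtained by attaching the factors to a new vertex, the *root*, and joining the paired leaves. Let $N^\diamond(y_1,y_2,y_3)$ be the term with no pairs, that is, $N^\sharp$ with the Wick product $\diamond$ in place of the ordinary product. The same conventions apply to $N^\sharp[y_1,y_2]$.

**Lemma 8.** *Let $e$ be null, and let $y,y'$ be sums of tree fields and null fields. Then $\max_k\|e_k\|_{L^2}$ and $\|N^\sharp[e,y]\mathbf 1_B\|_F$ are negligible. Moreover, $N^\sharp$ applied to $e,y,y'$ in any order is null.*

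*Proof.* The first claim is (S1). For the others, let $E$ be the vertex set of a network carrying a term of $e$, and fix a cycle in it. In the glued network, the vertices outside $E$, together with a marker at the end of the output leg, form a connected set $U$. The graph induced on $E$ has no triple edge.

Each reduction step therefore deletes at least one vertex of $U$. If it also deletes a vertex of $E$, that vertex has three edges to $U$, so it is not on the cycle. Since $U$ is connected to the marker, the new edge has an endpoint in $U$. Thus $U$ stays connected and no edge is created inside $E$.

By induction the cycle survives the reduction, which proves the last claim. The cycle avoids the root, so (S2) proves the matrix bound. ∎

Each edge of a partly reduced network replaces a connected piece of the original network with two ends. We call that piece its *strand*. A tree with a vertex has at least four legs, and leaves of the same tree are never paired. So a strand whose vertices lie in a single tree is a bare edge.

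**Lemma 9.** *Let $r\in\{2,3\}$.*

*(a) Attach $r$ trees to a root $\mathsf v$, and pair some leaves lying in different trees. Suppose that, at some stage of reduction, these $r$ edges at $\mathsf v$ all end at one vertex $\mathsf w$. Then $\mathsf w$ is the top of one of the trees. Each other tree is completely paired with one branch of $\mathsf w$, and there are no other pairs.*

*(b) Let $\mathsf T,\mathsf T'$ be trees whose roots $\mathsf v,\mathsf v'$ each carry a leg and $r$ branches. If $r=2$, join $\mathsf v$ to $\mathsf v'$. Pair some leaves of $\mathsf T$ with leaves of $\mathsf T'$. Suppose that, at some stage, the $r$ branch edges at $\mathsf v$ all end at one vertex $\mathsf w\ne\mathsf v'$. Then their strands contain every vertex of $\mathsf T$ except $\mathsf v$.*

*Proof.* (a) Each tree not containing $\mathsf w$ lies entirely in the strand that it starts. The remaining strand therefore lies in the tree containing $\mathsf w$, and is bare. So $\mathsf w$ is the top of that tree. Each other strand consists of one of the other trees and one branch of $\mathsf w$.

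(b) The strands avoid $\mathsf v'$, which carries a leg. If $\mathsf w\in\mathsf T$, they avoid all of $\mathsf T'$ and form a cycle in $\mathsf T$, which is impossible. So $\mathsf w\in\mathsf T'$, and each branch of $\mathsf v$ lies in its strand. ∎

## 5. Approximate solutions on the whole lifespan

Regard $R(t,s)$ and $\Sigma(t,s)$ as Fourier multipliers. Define tree fields by $y^{-1}=y^0=0$ and
$$y^{m+1}(t)=R(t,0)a(0)+\int_0^tR(t,s)N^\diamond(y^m(s))\,ds.\tag{11}$$
Their covariances are real. Indeed, a tree with $n$ vertices has a kernel in $i^n\mathbb R$, and trees of different sizes are orthogonal. Let $\Sigma^m$ be given by (4) with $G$ replaced by $G^{m-1}$, where $G^{-1}=0$. By Lemma 3, $\Sigma^m\to\Sigma$ uniformly.

**Lemma 10.** *Fix $m,m'$ and let $L\to\infty$.*

*(a) We have $\mathbb E\,y^m_k(t)\overline{y^{m'}_k(s)}-G_k^{\min(m,m')}(t,s)\to0$ uniformly.*

*(b) Formula (5) holds with $y^m,G^m$ in place of $a,G$.*

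*(c) There are deterministic multipliers $\Sigma^{m,L}$, with $\Sigma^{m,L}-\Sigma^m\to0$ locally uniformly, such that*
$$N^\sharp(y^m(t))=N^\diamond(y^m(t))-\int_0^t\Sigma^{m,L}(t,s)y^{m-1}(s)\,ds+\text{a null field}.\tag{12}$$

*Proof.* (a) The two terms of (11) lie in different Wiener chaoses. The covariance of two terms $N^\diamond$ is a sum over complete pairings of two trees $\mathsf T,\mathsf T'$, with roots $\mathsf v,\mathsf v'$. By Lemma 7, a pairing is negligible unless it reduces to a bare edge.

In that case $\mathsf v$ is deleted together with some $\mathsf w$. If $\mathsf w\ne\mathsf v'$, Lemma 9(b) shows that the part beyond $\mathsf w$ is a strand inside $\mathsf T'$ containing $\mathsf v'$. This is impossible. So $\mathsf w=\mathsf v'$, and the branches are paired one to one.

All such pairings sum to $2\lambda^2\sum_{\rm generic}c_{k_1}c_{k_2}c_{k_3}$, where $c$ is the covariance of the preceding iterates. Lemma 4(d) and induction prove (a).

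(b) Expand the moment over complete pairings. By Lemma 7, a component with at least four legs has entries $o(1)$: they are $O(\lambda)$ in case (I), and negligible otherwise. The pairings in which every component has two legs sum to the Gaussian formula with the exact covariances. Apply (a).

(c) Any pair creates a cycle through the root. So a term with pairs is null unless the root is deleted. By Lemma 9(a), we only need the pairings in which two factors are completely paired with two branches of the third.

Put $c_k=\mathbb E\,y^m_k(t)\overline{y^{m-1}_k(s)}$. Expanding the first factor by (11) gives two such pairings, with sum
$$2(-i\lambda)^2\int_0^t\sum_{\rm generic}R_{k_1}(t,s)c_{k_2}c_{k_3}\,y_k^{m-1}(s)\,ds.$$
The third factor gives the same expression with $k_1,k_3$ exchanged. The second factor is conjugated, and gives $2(-i\lambda)(i\lambda)c_{k_1}R_{k_2}c_{k_3}$ in the summand. These terms define $\Sigma^{m,L}$. Its convergence follows from (a) and Lemma 4(d). ∎

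For time-dependent fields and random operators that depend on $L$, define the seminorms
$$|y|=\sum_B\limsup_{L\to\infty}\sup_t\max_{k\in B}\|y_k(t)\|_{L^2},\qquad[\![y]\!]=\sup_{A\ge1}\limsup_{L\to\infty}\sup_t\|y(t)\|_{A\Lambda^4},$$
$$[\![M]\!]=\sup_B\sum_{B'}\sup_{A\ge1}\limsup_{L\to\infty}\sup_t\|\mathbf 1_{B'}M(t)\mathbf 1_B\|_{L^{A\Lambda^4}}.$$
The supremum over $A$ lets us use Hölder's inequality without loss. Since $\sum_B\langle q_B\rangle^{-5/2}<\infty$, Lemmas 3 and 10(a) give
$$\sup_m|y^m|<\infty,\qquad|y^m-y^{m'}|\to0\quad(m,m'\to\infty).\tag{13}$$
The next lemma turns this information about variances into operator bounds.

**Lemma 11.** *(a) For tree fields $y,y'$ we have $[\![N^\diamond[y,y']]\!]\le C|y||y'|$, with $C$ independent of their degrees.*

*(b) The sequence $N^\sharp[y^m,y^m]$ is bounded and Cauchy for $[\![\cdot]\!]$.*

*Proof.* (a) Restrict the root rectangle to four boxes and one sector, and call the resulting matrix $X$. By (S2) and (F2), $X=X^++X^-$ up to a negligible error, where $X^+$ contains only creation operators and $X^-$ only annihilation operators. The adjoint of $X^-$ has the same form as $X^+$. So it suffices to bound $(X^+)^*X^+$.

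Normal ordering expresses this product as a sum over pairings of two trees $\mathsf T,\mathsf T'$ as in Lemma 9(b). Their roots $\mathsf v,\mathsf v'$ are joined by an edge with label $k$. The root $\mathsf v$ carries the input $l$, and $\mathsf v'$ carries the output $l'$. Unpaired leaves of $\mathsf T$ are outputs, and those of $\mathsf T'$ are inputs.

The pairings that match the branches completely, one to one, sum to a diagonal matrix. By Lemma 4(b), its entries are at most $C\max\mathbb E|y_b|^2\max\mathbb E|y'_c|^2$, with the maxima over the two boxes. We show that all other pairings are negligible.

With no pairs, the network is a tree with inputs and outputs on both sides of the edge $\mathsf v\mathsf v'$. It is not of type (I).

With at least one pair, that edge lies on a cycle. The roots are adjacent and each carries a leg, so they can only be deleted together. This happens only for the pairings already counted. Otherwise both survive, and we may assume that the reduction is a ladder with $\mathsf v,\mathsf v'$ on rungs.

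* If they lie on different rungs, Lemma 9(b) shows that the rung of $\mathsf v'$ and its strands lie in $\mathsf T'$. This gives a cycle in a tree, which is impossible.
* If they form one rung, Lemma 7 lets us assume that they carry the same rectangle, and that $l$ equals the label of the edge entering the rung at $\mathsf v'$. Hence $l\ne l'$. But $l$ and $l'$ have the same position relative to $k$, so they are the two neighbours of $k$. This contradicts (7).

Now apply (F1) and sum over boxes.

(b) Consider a term of $N^\sharp[y^m,y^m]$ with at least one pair. By (S2) and Lemma 9(a), it is negligible unless one factor is completely paired with one branch at the top $\mathsf w$ of the other.

Sum these pairings using (11). The paired parts give a covariance. The root and $\mathsf w$ then form a rung, and the two remaining branches of $\mathsf w$ appear as a Wick product. By Lemma 7, in every flattening we may assume that the labels of these two branches are the matrix indices $k,l$, in some order.

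We may also replace their Wick product by the ordinary product. Indeed, each additional pairing creates a cycle through $\mathsf w$ that avoids the root. The vertex $\mathsf w$ is doubly joined to the root and is never deleted. So (S2) applies.

Therefore, up to a negligible error,
$$N^\sharp[y^m,y^m]=N^\diamond[y^m,y^m]+\int_0^tY\big(y^{m-1}(s),y^{m-1}(s),y^{m-1}(s),y^m(t)\big)\,ds.\tag{14}$$
Here $Y$ does not depend on $m$. It is a sum of at most twelve real-multilinear expressions of the form
$$Y(y_1,y_2,y_3,y_4)_{kl}=\pm\,y_{1,k}^\pm\,y_{2,l}^\pm\;\lambda^2\sum_{b,c}R_b(t,s)\,\mathbb E\big[y_{3,c}\overline{y_{4,c}}\big],$$
where the sum is over generic rectangles with corners $k,l,b,c$ in fixed positions.

Restrict $k,l,c$ to boxes, and let $S_{kl}$ be $\lambda^2$ times the number of these rectangles. Its row and column sums are at most $C$, and $S_{kl}\le C/L$. If $|W_{kl}|\le S_{kl}$, the Cauchy–Schwarz inequality gives
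$$\big\|(y_{1,k}^\pm W_{kl}y_{2,l}^\pm)_{kl}\big\|\le\max_k\Big(\sum_lS_{kl}|y_{2,l}|^2\Big)^{1/2}\max_l\Big(\sum_kS_{kl}|y_{1,k}|^2\Big)^{1/2}.$$
Each square root has mean at most $C\max\|y_{i,\cdot}\|_{L^2}$, with the maximum over the relevant box. It is also a $CL^{-1/2}$-Lipschitz function of $y_i$.

For $p=A\Lambda^4$, a tree field has $\|y_i\|_p\le\Lambda^{O(1)}$, by Lemma 7, (F1) and (F2). So by (9) the fluctuation of each square root is $O(L^{-1/2}\Lambda^{O(1)})$ in $L^p$. The maximum over $O(L^2)$ indices costs a bounded factor.

Summing over boxes gives $[\![Y]\!]\le C\|R\|_\infty\prod|y_i|$. Now (b) follows from (a), (13), (14) and multilinearity. ∎

The fields $y^m$ need not have a small residual for $[\![\cdot]\!]$, because a null field can have a derivative of order one. We therefore define corrected iterates by $z^{-1}=z^0=0$ and
$$z^{m+1}(t)=R(t,0)a(0)+\int_0^tR(t,s)\Big[N^\sharp(z^m(s))+\int_0^s\Sigma^{m,L}(s,r)z^{m-1}(r)\,dr\Big]ds.\tag{15}$$

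**Proposition 12.** *Each $z^m-y^m$ is null. Moreover,*
$$\sup_m[\![z^m]\!]<\infty,\qquad[\![\partial_tz^m-N_0(z^m)]\!]\to0\quad(m\to\infty).$$

*Proof.* The first claim follows by induction from (11), (12) and Lemma 8.

Let $M^m$ be the derivative of $z\mapsto N^\sharp(z)$ at $z^m$. It is a sum of three maps $N^\sharp[z^m,z^m]$. By Lemma 8 we may replace $z^m$ by $y^m$ in these maps without changing them for $[\![\cdot]\!]$. So $M^m$ is bounded and Cauchy, by Lemma 11.

Differentiate (15) in $g$. The nonlinear term becomes $M^mDz^m$. Since $L\to\infty$ is taken first, we may replace $\Sigma^{m,L}$ by $\Sigma^m$. For $K\ge1$, the numbers $b_m=[\![e^{-Kt}z^m]\!]$ therefore satisfy
$$b_{m+1}\le C+\frac CK(b_m+b_{m-1}).$$
They are bounded if $K$ is large. Similarly, $d_{m,m'}=[\![e^{-Kt}(z^m-z^{m'})]\!]$ satisfies
$$d_{m+1,m'+1}\le\frac CK(d_{m,m'}+d_{m-1,m'-1})+o(1)\qquad(m,m'\to\infty).$$
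Taking the upper limit shows that $z^m$ is Cauchy.

Finally, (2) and (15) give
$$\partial_tz^{m+1}=N^\sharp(z^m)+\int_0^t\big[\Sigma^{m,L}(t,s)z^{m-1}(s)-\Sigma(t,s)z^{m+1}(s)\big]\,ds.$$
The integral tends to zero for $[\![\cdot]\!]$. So does $N^\sharp(z^m)-N_0(z^{m+1})$, by Proposition 6. ∎

## 6. Comparison with the true solution

**Proposition 13.** *For every $q<\infty$,*
$$\lim_{m\to\infty}\limsup_{L\to\infty}\sup_{t,k}\|a_k(t)-z^m_k(t)\|_{L^q}=0.$$

*Proof.* Put $P=\Lambda^4$ and $A_0=1+\sup_m[\![z^m]\!]$. Fix a small $\eta>0$ and take $m$ large. By Propositions 6 and 12, $[\![\partial_tz^m]\!]<\infty$. So a Bernstein polynomial $z(t)$ of $z^m(t)$, of large fixed degree in $t$, satisfies for large $L$ and all $t$
$$\|z\|_P\le A_0,\qquad\|z-z^m\|_P\le\eta,\qquad\Big\|a(0)+\int_0^tN_0(z)\,ds-z\Big\|_{P/3}\le\frac\eta2.\tag{16}$$
Constants $C$ below do not depend on $\eta$ or $m$.

**Step 1: time oscillations.** Let $f$ be a polynomial of degree at most $\Lambda^6$ with values in a normed space. Markov's polynomial inequality on $[0,\tau]$ states that $\sup\|f'\|\le2\tau^{-1}(\deg f)^2\sup\|f\|$. It has two consequences.

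First, $\sup\|f\|$ is at most twice the maximum over $\lceil L\rceil$ equally spaced points. Second, for $J\ne0$, the function $e^{iJ\omega t}f$ has the primitive $e^{iJ\omega t}F$, where
$$F=\sum_{r\ge0}(-1)^r(iJ\omega)^{-r-1}f^{(r)},\qquad\sup\|F\|\le\frac{2\sup\|f\|}{|J|\omega}.\tag{17}$$

Consider finite sums $y=\sum_{J\in\mathbb Z}e^{iJ\omega t}y_J(t)$, where each $y_J$ is a field-valued polynomial of degree at most $\Lambda^3$, supported in $|k|\le\Lambda^3$. For a constant $K$ to be chosen, set
$$\|y\|_{p,*}=\sup_te^{-Kt}\|y_0(t)\|_p+\sqrt\omega\sum_{J\ne0}\sup_te^{-Kt}\|y_J(t)\|_p.$$
Write $\mathcal D(y,y',y'')=\int_0^t\mathcal N_s(y,y',y'')\,ds=\mathcal D_0+\mathcal D_1$, where $\mathcal D_0=\int_0^tN_0(y_0,y'_0,y''_0)\,ds$. With Hölder exponents as in Proposition 6,
$$\|\mathcal D_1(y,y',y'')\|_{p,*}\le C_K\Lambda^6\omega^{-1/2}\|y\|_{p_1,*}\|y'\|_{p_2,*}\|y''\|_{p_3,*}.\tag{18}$$

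To see this, fix the input indices $J_1,J_2,J_3$, and put $J=j+J_1-J_2+J_3$. For $J\ne0$, use (17) and Proposition 6. There are $L^{O(1)}$ values of $j$, so $\sum1/|J|\le C\Lambda$. A term of $\mathcal D_1$ with $J=0$ has some $J_i\ne0$, and that input supplies the factor $\omega^{-1/2}$.

**Step 2: a very accurate approximate solution.** Let $n_*=\lceil\Lambda^2\rceil$. Define $w_0=z$, $w_1=a(0)+\mathcal D(z,z,z)-z$, and
$$w_{n+1}=\sum_{n_1+n_2+n_3=n}\mathcal D(w_{n_1},w_{n_2},w_{n_3}),\qquad1\le n<n_*.$$
The degree in $t$ and the radius of the support of $w_n$ grow at most linearly in $n$. So Step 1 applies for large $L$.

Put $b_n=\|w_n\|_{P/(2n+1),*}$. These exponents satisfy Hölder's relation in the recursion, because $\sum(2n_i+1)=2(n+1)+1$. By (16) and (18), $b_1\le\eta$.

The three terms with two factors $w_0$ contribute at most $(CA_0^2/K+o(1))b_n$. Fix $K$, depending only on $A_0$, so that this is at most $b_n/4$. Then
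$$b_{n+1}\le\tfrac14b_n+C\sum_{n_1+n_2=n}b_{n_1}b_{n_2}+C\sum_{n_1+n_2+n_3=n}b_{n_1}b_{n_2}b_{n_3},$$
where now all $n_i\ge1$. Thus $s_n=\sum_{i=1}^n2^ib_i$ satisfies $s_{n+1}\le2\eta+\frac12s_n+2C(s_n^2+s_n^3)$. For small $\eta$, induction gives $s_n\le8\eta$.

Let $\tilde a=\sum_{n\le n_*}w_n$ and $p=\Lambda^2/10$. Then
$$\tilde a(0)=a(0),\qquad\|\tilde a-z\|_{3p,*}\le8\eta.\tag{19}$$
The residual $\mathcal E=\mathcal N_t(\tilde a)-\partial_t\tilde a$ is the sum of the terms $\mathcal N_t(w_{n_1},w_{n_2},w_{n_3})$ with $n_i\le n_*$ and $\sum n_i\ge n_*$. Hence $\|\mathcal E(t)\|_p\le L^C2^{-n_*}$.

**Step 3: the linearized flow.** Let $\mathsf P$ be the projection onto the boxes with $|q_B|\le L^{10}$. Give its range the norm
$$\|w\|_{\mathcal X}=\sum_Be^{|q_B|/L}\|\mathbf 1_Bw\|_{\ell^2}.$$
Let $M(t)$ be the derivative of $\mathsf P\mathcal N_t$ at $\tilde a(t)$ on this space, viewed as a complex-linear operator on pairs $(w,\bar w)$. Then $M=\sum_{|J|\le L^C}e^{iJ\omega t}M_J(t)$, where the $M_J$ are polynomials of degree at most $2\Lambda^3$.

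The operator $M$ couples only frequencies whose moduli differ by $O(\Lambda^3)$, so the weight costs a bounded factor. By Proposition 6 and (19), on each input box and at each time, the $L^p$ norm of $M_J$ is at most $C\Lambda^5$. That of $M_0$ is at most $C$, because its terms with $j\ne0$ contain an oscillating component of $\tilde a$.

There are $L^{O(1)}$ boxes, indices $J$ and grid times, and $p=\Lambda^2/10$. By Chebyshev's inequality and (10), outside an event of probability $O(L^{-A})$ for every $A$, we have
$$\sup_t\|M_0\|\le C,\qquad\sup_{t,J}\|M_J\|\le\Lambda^6,\qquad\sup_t\|\tilde a\|_{\ell^1}\le L^3,\qquad\int_0^\tau\|\mathcal E\|_{\ell^1}\,dt\le2^{-n_*/2}.\tag{20}$$

Fix a realization satisfying (20). Let $U(t,s)$ be the propagator of $M$. Put $U_0=I$ and $U_{n+1}(t,s)=\int_s^tM(r)U_n(r,s)\,dr$. For fixed $s$, use the norm of Step 1 with operator norms and the weight $e^{-K'|t-s|}$.

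For $n\le n_*$, all degrees are at most $\Lambda^6$. The proof of (18) shows that each iteration multiplies the norm by at most $C/K'+C_{K'}\Lambda^7\omega^{-1/2}$. This is at most $1/2$ for a suitable constant $K'$. So $\|U_n(t,s)\|\le C2^{-n}$ for $n\le n_*$. Now
$$U(t,s)=\sum_{n\le n_*}U_n(t,s)+\int_s^tU(t,r)M(r)U_{n_*}(r,s)\,dr,$$
and $\|M\|\le L^C$. It follows that $\sup\|U(t,s)\|\le C$.

**Step 4: the true solution.** Let $a'$ solve $\partial_ta'=\mathsf P\mathcal N_t(a')$ with $a'(0)=a(0)$. The trilinear norm of $\mathcal N_t$ for the weighted norm is at most $L^C$. So, while $\|w\|_{\mathcal X}\le1$, the difference $w=a'-\tilde a$ satisfies
$$\partial_tw=Mw+\mathcal E+O(L^C\|w\|_{\mathcal X}^2).$$
Step 3 and a continuity argument give $\sup_t\|w\|_{\mathcal X}\le C2^{-n_*/2}$.

In particular $\|a'\|_{\ell^1}\le2L^3$. Because of the exponential weight,
$$\|(1-\mathsf P)\mathcal N_t(a')\|_{\ell^1}\le L^Ce^{-L^9}.$$
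The trilinear norm of $\mathcal N_t$ on $\ell^1$ is at most 1. Gronwall's inequality in $\ell^1$, with rate $CL^6$, gives $\sup_t\|a-a'\|_{\ell^1}\le e^{-L}$.

When (20) fails, we use $|a_k(t)|\le\|a(0)\|_{\ell^2}$, whose moments are polynomial in $L$, and (10) for $\tilde a_k$. Therefore $\sup_{t,k}\|a_k-\tilde a_k\|_{L^q}\to0$. By (10), (16) and (19), $\|\tilde a_k-z^m_k\|_{L^q}\le C_q\eta$. This holds for all large $m$, and $\eta$ is arbitrarily small. ∎

**Proof of Theorem 1.** The field $z^m-y^m$ is null and has fixed degree. By Lemma 8 and Gaussian hypercontractivity, its entries tend to zero in every $L^q$, uniformly in $k$ and $t$. So Proposition 13 also holds with $y^m$ in place of $z^m$. By Lemma 10(b), the moments of $y^m$ converge to the Gaussian moments with covariance $G^m$. Let $m\to\infty$, using Lemma 3 and Hölder's inequality. ∎

**Proof of Corollary 2.** Fix $L$, $\varepsilon$ and $g$. Let $V(t,y,x)=\sum_kV_k(t,y)e^{ik\cdot x}$ be the periodic solution with datum $e^{-|y|^2/2}u(0,x)$, where $y\in\mathbb R^2$ is a parameter. The periodic flow depends smoothly on the amplitude and vanishes with it. So $V$ is smooth in $x$ and Schwartz in $y$ on bounded time intervals.

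The function $V(t,hx,x)$ is bounded in the algebra $\mathcal FL^1(\mathbb R^2)$, uniformly in $h$. It solves NLS up to the error $2h\nabla_y\cdot\nabla_xV+h^2\Delta_yV$, which is $O(h)$ in that algebra. The linear flow is an isometry there. By Gronwall's inequality, $u^h-V(t,hx,x)=O(h)$ in $\mathcal FL^1$ on $[0,T\tau]$.

Hence $\widehat{u^h}(t)\to(2\pi)^2\sum_kV_k(t,0)\delta_k$ against bounded continuous functions, and $V(t,0,\cdot)=u(t)$. Letting $\sigma\to0$, the process in the statement converges to $a_k(t)$ for every $g$. Theorem 1 and the method of moments finish the proof. ∎
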